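\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\title{Quasi-projectivity of K\"ahler algebraic spaces\\
and an algebraic structure on $\C^n$ which is not a scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}
{\bf Abstract}.
\end{center}

A compact algebraic space with a K\"ahler metric is projective,
provided that it is smooth [Mo] or has 1-rational singularities [Na].
We determine what becomes of this criterion without compactness.
An algebraic space with log terminal singularities is
quasi-projective if and only if it has a K\"ahler metric in which
every algebraic curve has finite area (Theorem 7). The earlier
criteria of Schumacher--Tsuji [ST] (see also [Ko]) and
Li--Wang--Xu [LWX] start from a line bundle on a compactification.
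Here no line bundle is given, and the metric need not be complete.

We then show that the condition on areas cannot be dropped, and that
no property of the complex manifold alone characterizes
quasi-projectivity. For $n\geq 13$ there is a smooth separated
algebraic space which is biholomorphic to $\C^n$ but is not a scheme.
There is also a smooth variety which is biholomorphic to an affine
variety but is not quasi-projective (Theorem 14). The Stein
varieties of Serre [Ha, VI.3] and Neeman [Ne] fail to be affine,
but they are still quasi-projective.
\medskip

\begin{center}
{\bf 1. Quasi-projectivity of a K\"ahler algebraic space}
\end{center}

Algebraic spaces are separated and of finite type over $\C$. Curves
are closed, irreducible and algebraic. Throughout this section $X$ is
an irreducible normal algebraic space of dimension $n$. A K\"ahler
form on $X$ is given locally as $dd^c$ of a smooth strictly
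plurisubharmonic (psh) function in a local embedding. We use the
terminology of [KM] for pairs, and $\equiv$ denotes numerical
equivalence.
\medskip

{\bf Definition 1}. (1) $X$ has {\em log terminal singularities} if
$(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$.

(2) A K\"ahler form $\omega$ on $X$ is {\em finite on curves} if
$\int_C\omega<\infty$ for each curve $C\subset X$.
\medskip

Manifolds, spaces with quotient singularities and spaces with
symplectic singularities satisfy (1) with $\Delta=0$. Up to
Proposition 5 we fix $\Delta$ and $\omega$ as in Definition 1.

As in [Na], we shall replace a transcendental class by a real divisor
having the same degree on all curves. We then run a minimal model
program. For proper spaces this method goes back to Shokurov [Sh];
see [BCHM], [VP] and [HLX]. In our case the program modifies the
boundary and may also modify $X$. The point is that it can be kept
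away from any given finite subset of $X$.
\medskip

{\bf Proposition 2}. {\em Let $Y$ be a projective manifold,
$V\subset Y$ the complement of a divisor $B$, and $\pi:V\to X$ a
proper birational morphism. Then $\pi^*\omega$ extends to a closed
positive current on $Y$.}
\medskip

{\em Proof}. Embed $Y$ in a projective space and consider the curves
$C_\lambda$ cut out transversally by $n-1$ hyperplanes. The function
$\lambda\mapsto\int_{C_\lambda\cap V}\pi^*\omega$ is finite and lower
semicontinuous. By Baire's theorem it is bounded on a non-empty open
set $O$ of parameters.

Let $B_0$ be a component of $B$. It meets a curve with parameter in
$O$, say at $y$. Choose $n$ curves through $y$, with parameters in
$O$, whose tangent lines at $y$ are independent. If the $j$-th curve
is $\ell_1=\dots=\ell_{n-1}=0$, put
$g_j=(\ell_1/\ell_0,\dots,\ell_{n-1}/\ell_0)$, where $\ell_0$ is a
linear form not vanishing at $y$. Near $y$, the map $g_j$ is a
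submersion whose fibers lie on curves with parameters in $O$. Let
$\nu$ be the Euclidean volume form of $\C^{n-1}$. By Fubini's
theorem, $\pi^*\omega\wedge\sum_j g_j^*\nu$ is integrable near $y$.
The $(n-1,n-1)$-form $\sum_j g_j^*\nu$ is strictly positive at $y$, so
$\pi^*\omega$ has finite mass near $y$. By [Sk] it extends there as a
closed positive current.

A closed positive $(1,1)$-current outside a divisor extends across
the whole divisor as soon as it extends across one point of each
component [Si]. This proves the proposition.
\medskip

{\bf Definition 3}. Let $X'\subset X$ be a dense Zariski open set. A
{\em model} $(Y,V,\pi,d)$ of $X'$ consists of a $\Q$-factorial
projective variety $Y$ with rational singularities, a Zariski open
set $V\subset Y$, a proper birational morphism $\pi:V\to X'$ and an
$\R$-divisor $d$ on $Y$, subject to the following condition. There is
a $(1,1)$-current $T$ on $Y$ with local psh potentials such that
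$T|_V=\pi^*\omega$ and $([T].C)=(d.C)$ for all curves $C\subset Y$.
\medskip

{\bf Lemma 4}. {\em Let $(Y,V,\pi,d)$ be a model of $X'$.}

(1) {\em Let $C\subset Y$ be a curve meeting $V$. If $\pi(C\cap V)$
is a point, then $C\subset V$ and $(d.C)=0$. Otherwise}
$$(d.C)\geq\int_{\pi(C\cap V)}\omega>0.$$

(2) {\em Let $f:Y\dashrightarrow Y'$ be a birational map to a
$\Q$-factorial projective variety with rational singularities, such
that $f^{-1}$ contracts no divisor. Assume that $\pi f^{-1}$ is a
proper morphism $\pi':V'\to X''$ between dense Zariski open sets of
$Y'$ and $X'$. Then $(Y',V',\pi',f_*d)$ is a model of $X''$.}
\medskip

{\em Proof}. (1) In the first case $C\cap V$ is compact, so
$C\subset V$ and $(d.C)=\int_C\pi^*\omega=0$. In the second case the
potentials of $T$ are not identically $-\infty$ on any open part of
$C$. Hence $T$ induces a positive measure of mass $(d.C)$ on the
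normalization of $C$. Over $V$ this measure is $\pi^*\omega$.

(2) We may assume that $X''=X'$. Let $p:\tilde Y\to Y$ and
$q:\tilde Y\to Y'$ be a common projective resolution. By properness,
$p^{-1}(V)=q^{-1}(V')$. The divisor $\Theta:=q^*f_*d-p^*d$ is
$q$-exceptional. Over $V'$ it is $q$-numerically trivial by (1), so it
vanishes there by the negativity lemma [KM, 3.39].

The class of $p^*T+[\Theta]$ has degree zero on every curve
contracted by $q$. Since $Y'$ has rational singularities, such a
class is the pull-back of the class of a smooth form $\theta$ with
local potentials on $Y'$ [HP, Lemma 3.3]. Write
$p^*T+[\Theta]=q^*\theta+dd^cu$. Outside a subset of codimension at
least two of the normal variety $Y'$, the function $u$ is
$\theta$-psh. Hence it extends to a $\theta$-psh function on $Y'$.
The current $\theta+dd^cu$ has the same degree as $f_*d$ on every
curve. It equals $\pi'^*\omega$ on $V'$ because $\Theta$ vanishes
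over $V'$.
\medskip

{\bf Proposition 5}. {\em Given $m_0>0$, there are a model
$(Y,V,\pi,d)$ of $X$ with $Y$ smooth, effective $\R$-divisors
$\Delta_0,\Delta_1$ on $Y$ and a real number $m>m_0$ with the
following properties.}

(a) {\em $(Y,\Delta_0)$ and $(Y,\Delta_1)$ are klt, $\Delta_1$ is big,
and $\Delta_1\equiv\Delta_0+md$.}

(b) {\em $K_Y+\Delta_0\equiv N+\lambda d$, where $\lambda\in\R$ and
$N$ is an $\R$-divisor such that $N|_V-\pi^*(K_X+\Delta)$ is
effective and $\pi$-exceptional.}

(c) {\em $m$ does not lie in the field generated by the coefficients
of $\Delta_0$ and $d$.}
\medskip

{\em Proof}. (i): By Chow's lemma and Hironaka's theorem there are a
projective manifold $Y_0$, the complement $V_0\subset Y_0$ of a
divisor, and a log resolution $\pi_0:V_0\to X$ of $(X,\Delta)$. Write
$$K_{V_0}+\Delta'=\pi_0^*(K_X+\Delta)+E,$$
where $\Delta'$ and $E$ are effective without common components. Then
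$E$ is exceptional. We denote the closure of $\Delta'$ by the same
symbol and arrange that it has simple normal crossings. Thus
$(Y_0,\Delta')$ is klt.

Let $T_0$ be an extension of $\pi_0^*\omega$ as in Proposition 2.
Numerical and rational homological equivalence agree for 1-cycles on
$Y_0$. So there is an $\R$-divisor $d_0$ with the same degree as
$[T_0]$ on every curve.

(ii): We use Demailly's approximation theorem [De] in the following
form. Let $T$ be a closed positive $(1,1)$-current on $Y_0$, let $A$
be an ample $\R$-divisor, and let $\eta>0$. Then there are a
birational morphism $\mu:Y\to Y_0$ from a projective manifold and an
effective $\R$-divisor $F$ on $Y$ such that
$$\mu^*T\geq[F],\qquad \mu^*([T]+\eta A)-F\ \text{ is nef}.\eqno(*)$$
Here $F$ is the divisor of poles of an approximation to $T$ with
analytic singularities. We are free to blow up $Y$ further.

The class of a closed positive current whose absolutely continuous
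part has positive total Monge--Amp\`ere mass is big [Bo]. So
$[T_0]-2A_0$ contains a closed positive current for a small ample
$\Q$-divisor $A_0$. Apply $(*)$ to this current, with $A=A_0$ and
$\eta=1$. We find that $\mu^*(d_0-A_0)-F$ has non-negative degree on
all curves. Hence $d_0-A_0$ is pseudo-effective and $d_0$ is big.

(iii): For small $\lambda>0$ we can therefore write
$\lambda d_0\equiv A+G$, with $A$ ample, $G$ effective and
$(Y_0,\Delta'+G)$ klt. Apply $(*)$ to $T_0$, this $A$ and
$\eta=1/(2m_0+2)$. We take $\mu$ to be also a log resolution of
$(Y_0,\Delta'+G)$. Put
$$V=\mu^{-1}(V_0),\qquad\pi=\pi_0\mu,\qquad d=\mu^*d_0-F.$$
As $T_0$ is smooth on $V_0$, the divisor $F$ is disjoint from $V$. The
current $\mu^*T_0-[F]$ shows that $(Y,V,\pi,d)$ is a model. Write
$$K_Y+\Delta''=\mu^*(K_{Y_0}+\Delta'+G)+E',$$
with $(Y,\Delta'')$ klt and $E'$ effective and $\mu$-exceptional.

For $0\leq c\leq m_0+1$ the divisor
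$$\mu^*A+cd=(1-c\eta)\mu^*A+c(d+\eta\mu^*A)$$
is nef and big. So it is numerically equivalent to an effective
divisor $\Gamma_c$ with $(Y,\Delta''+\Gamma_c)$ klt. Put
$\Delta_0=\Delta''+\Gamma_0$, choose $m\in(m_0,m_0+1)$ satisfying (c),
and put $\Delta_1=\Delta''+\Gamma_m$. Then (a) holds, and (b) holds
with $N=\mu^*(K_{Y_0}+\Delta')+E'+\lambda F$.
\medskip

We collect the remaining known results that we need.
\medskip

{\bf Theorem 6}. (1) ([BCHM, 1.4.2, 3.9.2]) {\em Let $(Y,\Delta)$ be a
projective $\Q$-factorial klt pair with $\Delta$ big. A
$(K_Y+\Delta)$-minimal model program with scaling terminates, either
with a Mori fiber space or with a model on which the transform of
$K_Y+\Delta$ is semi-ample.}

(2) ([Fu, Theorem 1.12]) {\em Let $Y$ be a normal variety and $\Delta$
an effective $\R$-divisor with $K_Y+\Delta$ $\R$-Cartier. Let
$\varphi:Y\to Z$ be a projective morphism such that $-(K_Y+\Delta)$ is
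$\varphi$-ample. Let $\Phi$ be a positive dimensional component of a
fiber, not contained in the non-lc locus of $(Y,\Delta)$. Then $\Phi$
is covered by rational curves $C$ with
$-(K_Y+\Delta.C)\leq2\dim\Phi$.}

(3) ([Be, Corollary 2]) {\em A normal variety in which each finite
set has an affine open neighborhood is quasi-projective.}
\medskip

{\bf Theorem 7}. {\em An algebraic space $X$ with log terminal
singularities is quasi-projective if and only if it has a K\"ahler
form which is finite on curves.}
\medskip

{\em Proof}. On a quasi-projective variety the Fubini--Study form is
finite on curves. Conversely, let $\omega$ be finite on curves. It is
enough to show that each finite set $\Sigma\subset X$ has a
quasi-projective Zariski open neighborhood, for then $X$ is a scheme
and Theorem 6 (3) applies.

Near each point of $\Sigma$, the form $\omega$ dominates a multiple
of the Euclidean form of a local embedding. An analytic curve through
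the center of a ball of radius $r$ has Euclidean area at least
$\pi r^2$ in that ball. Hence there is $\epsilon>0$ such that every
curve meeting $\Sigma$ has area at least $\epsilon$.

Apply Proposition 5 with $m_0=2n/\epsilon$, and run a
$(K_Y+\Delta_1)$-minimal model program with scaling
$$Y=Y_1\dashrightarrow Y_2\dashrightarrow\cdots\dashrightarrow Y_k.$$
We keep the symbols $K,\Delta_0,\Delta_1,N,d$ for the transforms on
each $Y_i$. The numerical equivalences in Proposition 5 persist.
\medskip

{\bf Claim}. {\em For each $i$ there is a model $(Y_i,V_i,\pi_i,d)$ of
a Zariski open neighborhood $X_i$ of $\Sigma$, compatible with the
birational maps, such that $(V_i,\Delta_0)$ is klt. No contraction in
the program is of fiber type.}
\medskip

Assume the claim. By Theorem 6 (1), $K+\Delta_1$ is the pull-back of
an ample $\R$-divisor under a morphism $\varphi:Y_k\to Z$ with
connected fibers onto a normal projective variety.

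By (b) and Lemma 4 (1), $K+\Delta_1$ is $\pi_k$-numerically
equivalent to the effective exceptional divisor
$N|_{V_k}-\pi_k^*(K_X+\Delta)$. Being $\pi_k$-nef, this divisor is
zero by the negativity lemma. So $\varphi$ contracts every curve
contracted by $\pi_k$.

Conversely, let $C$ be a curve contracted by $\varphi$. Then
$(K+\Delta_0.C)+m(d.C)=0$. Both intersection numbers lie in the field
of (c), so $(d.C)=0$. If $C$ meets $V_k$, it lies in a fiber of
$\pi_k$ by Lemma 4 (1).

Thus $V_k$ is a union of fibers of $\varphi$, and these are exactly
the fibers of $\pi_k$. Since $X_k$ and $Z$ are normal, $X_k$ is
isomorphic to the open subset $\varphi(V_k)$ of $Z$, as required.
\medskip

{\em Proof of Claim}. The model for $i=1$ is given by Proposition 5.
Suppose that we have the model for $i$, and let $\varphi:Y_i\to Z$ be
the next contraction, with extremal ray $R$.

(i): Assume that $(d.R)=0$. By Lemma 4 (1), each curve in $R$ which
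meets $V_i$ lies in a fiber of $\pi_i$. The fibers of $\varphi$ are
connected by chains of curves. So each fiber of $\varphi$ which meets
$V_i$ lies in a fiber of $\pi_i$. It follows that $\varphi$ is
birational, that $\varphi(V_i)$ is open, and that $\pi_i$ factors
through a proper morphism $\varphi(V_i)\to X_i$.

Put $X_{i+1}=X_i$ and let $V_{i+1}\subset Y_{i+1}$ be the inverse
image of $\varphi(V_i)$. We get a model by Lemma 4 (2). Since
$(K+\Delta_0.R)=(K+\Delta_1.R)<0$, this step does not decrease the
discrepancies of $K+\Delta_0$ [KM, 3.38]. So $(V_{i+1},\Delta_0)$ is
klt.

(ii): Assume that $(d.R)\neq0$. Suppose that a point
$y\in\pi_i^{-1}(\Sigma)$ lies on a positive dimensional component
$\Phi$ of a fiber of $\varphi$. Lemma 4 (1), applied to a curve in
$\Phi$ through $y$, gives $(d.R)>0$. Therefore
$$-(K+\Delta_0)\equiv-(K+\Delta_1)+md$$
is $\varphi$-ample. The pair $(Y_i,\Delta_0)$ is klt at $y$, so
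Theorem 6 (2) applies to $\Phi$. Taking a component of a limit of the
covering curves, we obtain a curve $C\subset\Phi$ through $y$ with
$-(K+\Delta_0.C)\leq2n$. Since $(d.C)\neq0$, this curve is not
contracted by $\pi_i$, and $(d.C)\geq\epsilon$ by Lemma 4 (1). Then
$$2n\geq-(K+\Delta_0.C)>m(d.C)\geq m\epsilon>2n,$$
which is absurd.

So $\varphi$ is birational, and its exceptional locus
$\mathrm{Exc}(\varphi)$ is disjoint from $\pi_i^{-1}(\Sigma)$. Put
$X_{i+1}=X_i\setminus\pi_i(V_i\cap\mathrm{Exc}(\varphi))$. The map
$Y_i\dashrightarrow Y_{i+1}$ is an open immersion on
$\pi_i^{-1}(X_{i+1})$. Let $V_{i+1}$ be its image and apply
Lemma 4 (2). This proves the claim.
\medskip

In the following two cases the areas are automatically finite.
\medskip

{\bf Corollary 8}. {\em Let $X$ be a smooth algebraic space with a
K\"ahler metric, complete or not. Then $X$ is quasi-projective in each
of the following cases.}

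(1) {\em The holomorphic sectional curvature is bounded above by a
negative constant.}

(2) {\em $X$ is the complement of a closed analytic subset of
codimension at least two in a Moishezon manifold.}
\medskip

{\em Proof}. The normalization of a curve in $X$ is a compact Riemann
surface with finitely many punctures. In case (1), the
Ahlfors--Schwarz lemma bounds the induced metric near a puncture by a
multiple of the Poincar\'e metric of the punctured disc. The latter has
finite area near the puncture. In case (2), the K\"ahler form extends
to a closed positive current on the Moishezon manifold [Si], and we
argue as in Lemma 4 (1).
\medskip

{\bf Remark}. For compact $X$, Theorem 7 is the log terminal case of
[Na, Theorem 6]. We do not know whether Theorem 7 holds for all
1-rational singularities.
\medskip

\begin{center}
{\bf 2. Sharpness: Stein algebraic spaces which are not
quasi-projective}
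\end{center}

In the examples of Hironaka type, projectivity is obstructed by
compact rational curves whose sum is homologous to zero. A Stein
manifold has no compact curves. We shall replace these curves by
copies of Serre's Stein surface, which obstruct ampleness in the same
way.

By an {\em affine bundle} we mean a torsor under a vector bundle. Let
$\G_m$ act on $x=(x_1,x_2)$ and $a=(a_1,a_2)$ with weight 1, and put
$$Z=\{(x,a):\ x\neq0,\ (a_1x_1+a_2x_2)^2=x_1^4+x_2^4\}/\G_m.$$
Setting $\xi=a_1x_1+a_2x_2$, we get a $\G_a$-torsor $p:Z\to E$ over
the elliptic curve $\xi^2=x_1^4+x_2^4$. Its class is the generator
$\xi/(x_1x_2)$ of $H^1(E,\mathcal O_E)$, so $Z$ is Serre's surface.
Every algebraic line bundle on $Z$ is the pull-back of a unique line
bundle on $E$, and thus has a degree. The next lemma is classical.
\medskip

{\bf Lemma 9}. (1) {\em A non-zero effective algebraic divisor on $Z$
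has positive degree. In particular $Z$ is not affine.}

(2) {\em $Z$ has a smooth strictly psh exhaustion $\psi_Z\geq0$ such
that $dd^c\psi_Z$ dominates a positive multiple of $dd^c\log|x|^2$,
and $\psi_Z\leq\mathrm{const}\cdot(1+|a|^2/|x|^2)$.}
\medskip

{\em Proof}. (1) A non-zero section of $p^*L$ is a polynomial of some
degree $k$ along the fibers. Its leading coefficient is a non-zero
section of $L$, so $\deg L\geq0$. If $\deg L=0$, this coefficient
vanishes nowhere. For $k>0$ the mean of the roots would then be a
section of $p$. Hence $k=0$ and the divisor is zero.

(2) Write $E=\C/\Lambda$. The quotient of $\C^2$, with coordinates
$(u,z)$, by the translations $(\lambda,\bar\lambda)$,
$\lambda\in\Lambda$, is a non-trivial $\G_a$-torsor over $E$. So it is
isomorphic to $Z$ as a holomorphic affine bundle. Take
$\psi_Z=|z-\bar u|^2$. We have $dd^c\psi_Z=dd^c(|u|^2+|z|^2)$, and the
other assertions follow from the compactness of $E$.
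\medskip

We now construct two algebraic spaces $U$ at the same time. Let $A$
be the affine line with coordinate $t$. We fix polynomials $r(t)$,
$\tau(t)$ and an \'etale map $A'\to A$, with a unit $s$ on $A'$ such
that $s^2=r$, as follows.
\smallskip

Case I: $r=1+t$, $\tau=t$, and $A'=\{s\in\A^1:s\neq0,-1\}$ with
$t=s^2-1$.
\smallskip

Case II: $r=1$, $\tau=t(1-t)$, and $A'=\{t\neq1\}\sqcup\{t\neq0\}$,
with $s=1$ on the first component and $s=-1$ on the second.
\smallskip

The superscript $\circ$ denotes the locus $\tau\neq0$. In both cases
$A'\to A$ is bijective over $\tau=0$. By \'etale descent we may
therefore define spaces, morphisms and affine bundles over $A$ by
giving them over $A^\circ$ and over $A'$, together with an
identification over $A'^\circ$. In Case II this is Zariski gluing, and
all the spaces below are schemes.

Put
$$S=\{(v,t)\in\mathfrak{sl}_2\times A:\ -\det v=r(t)\}.$$
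Then $S=\A^3$ in Case I. In Case II, $S=Q\times\A^1$, where $Q$ is the
smooth affine quadric surface. Let $y$ be a linear form on $\C^2$, of
weight $-1$, and put
$$Y'=\{(x,y,t'):\ x\neq0,\ t'\in A',\ y(x)=\tau\}/\G_m.$$
The formula $v=s(2\tau^{-1}x\otimes y-1)$ identifies $Y'^\circ$ with
$S^\circ\times_AA'$; here $x$ spans the eigenline of $v$ for the
eigenvalue $s$. Gluing $Y'$ to $S^\circ$, we get a smooth threefold
$Y$. The map $(\tau v,t):Y\to\mathfrak{sl}_2\times A$ is proper, as
one checks over $A^\circ$ and $A'$. So $Y$ is separated. It is a small
resolution of the nodal threefold $-\det v=\tau^2r$, with one
exceptional curve $\{y=0\}$ over each root of $\tau$.

Let $L_k$ be the line bundle on $Y'$ whose fiber coordinate has
weight $k$. For $k>0$, expanding $(y(x)/\tau)^{2k-1}=1$ gives functions
$p_1,p_2$ of weight $-k$, regular for $\tau\neq0$, with
$p_1x_1^k+p_2x_2^k=1$. The matrix with rows $(x_1^k,x_2^k)$ and
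$(-p_2,p_1)$ gives an isomorphism
$L_j^{\oplus2}\cong L_{j+k}\oplus L_{j-k}$ on $Y'^\circ$. It follows
that $L_1^{\oplus2}\oplus L_{-2}$ and $L_{-6}\oplus L_6$ are trivial
on $Y'^\circ$.

Give the variables $a=(a_1,a_2)$, $b=(b_1,b_2)$, $c_1$, $c_2$ the
weights $1,-1,-2,6$ respectively. Let $U'$ be the quotient by $\G_m$
of the set of $(x,y,t',a,b,c_1,c_2)$ with $x\neq0$, $y(x)=\tau$ and
$$(a_1x_1+a_2x_2)^2=x_1^4(1+b_1x_1)+x_2^4(1+b_2x_2).\eqno(**)$$
The map $U'\to Y'$ is a tower of two affine bundles. The first, with
coordinates $(a,c_1)$, is $L_1^{\oplus2}\oplus L_{-2}$. The second,
with coordinates $(b,c_2)$, is a torsor under the pull-back of
$L_{-6}\oplus L_6$. Since $Y'^\circ$ is affine, both are trivial for
$\tau\neq0$. We glue them successively to trivial bundles over
$S^\circ$.

The result is a tower $U\to Y$ of affine bundles of ranks 3 and 2. The
space $U$ is smooth and separated of dimension 8, and
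$U^\circ=S^\circ\times\A^5$. Over each root $t_0$ of $\tau$ the fiber
of $U\to A$ is smooth and irreducible. It contains a closed copy
$$Z_{t_0}=\{y=b=c_1=c_2=0\}$$
of the surface $Z$.
\medskip

{\bf Lemma 10}. {\em Let $g:M\to\C^k$ and $h:M\to\C^l$ be holomorphic
maps on a complex manifold, and let $\delta>0$. Assume that $h$ is an
immersion on $\{g\neq0\}$ and is proper on $\{|g|\geq\delta\}$. Let
$\psi\geq1$ be continuous and strictly psh near $\{|g|\leq\delta\}$,
proper on this set, and bounded by a polynomial in $|h|$ on
$\{|g|=\delta\}$. Put $\chi=m|g|^2(1+|h|^2)^m$ with $m$ large. Then the
function equal to $\max(\psi,\chi)$ on $\{|g|\leq\delta\}$ and to $\chi$
elsewhere is a continuous strictly psh exhaustion of $M$.}
\medskip

{\em Proof}. Where $g\neq0$, the function $\log\chi$ is strictly psh,
and hence so is $\chi$. We have $\chi>\psi$ near $\{|g|=\delta\}$ and
$\psi>\chi$ near $\{g=0\}$. So the function is continuous and strictly
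psh. It is proper on $\{|g|\leq\delta\}$ and on $\{|g|\geq\delta\}$.
\medskip

{\bf Proposition 11}. {\em $U$ is a Stein manifold.}
\medskip

{\em Proof}. We apply Lemma 10 twice.

(i): Let $M$ be the quotient by $\G_m$ of the set of
$(x,y,a,b,c_1,c_2)\in\C^{10}$ satisfying $x\neq0$ and $(**)$. For a
point of $M$, let $\rho$ be the norm of a representative with
$|x|=1$. Let $h$ be a finite system of monomials generating the ring
of $\G_m$-invariants of $\C^{10}$. Then $|h|$ is bounded by a
polynomial in $\rho$.

Conversely, $\rho$ is bounded by a polynomial in $|h|$ on any set
where $|x||b|$ or $|x||y|$ has a positive lower bound. Indeed, a
coordinate of negative weight times a suitable power of $x_i$ is
invariant. So is a coordinate of positive weight times a suitable
power of $b_i$ or $y_i$.

(ii): Put $g=(b_1x_1,b_2x_2)$. Where $g\neq0$, the orbits in
$\C^{10}$ are free and closed. So $h$ is an immersion on
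$\{g\neq0\}\subset M$ and is proper on $\{|g|\geq1/2\}$. For $|g|<1$
put
$$\tilde x_i=(1+g_i)^{1/4}x_i,\qquad
\tilde a_i=(1+g_i)^{-1/4}a_i,\qquad
\tilde b_i=(1+g_i)^{-1/4}b_i.$$
Then $\tilde b_i\tilde x_i=g_i$, and $(**)$ says that
$(\tilde x,\tilde a)$ is a point of $Z$. This identifies $\{|g|<1\}$
with the corresponding open set in a vector bundle over $Z$, with
fiber coordinates $(y,\tilde b,c_1,c_2)$. On it we define
$$\psi_1=1+K\psi_Z+|\tilde x|^2(|y|^2+|\tilde b|^2)
+|\tilde x|^4|c_1|^2
+\log\frac{|\tilde x|^{12}+|c_2|^2}{|\tilde x|^{12}}.$$
For large $K$, the form $dd^c(K\psi_Z-6\log|\tilde x|^2)$ is positive
on $Z$ by Lemma 9 (2). The remaining terms are locally psh, and their
sum is strictly psh along the fibers. Hence $\psi_1$ is strictly psh.
On $\{|g|\leq1/2\}$ it is proper and bounded by a polynomial in
$\rho$. By (i) and Lemma 10, $M$ has a continuous strictly psh
exhaustion $\psi_2\geq1$, which is again bounded by a polynomial in
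$\rho$.

(iii): The function $\tau$ is a local coordinate on $A$ at each of its
roots. So, for small $\delta>0$, the set $\{|\tau|<2\delta\}\subset U$
is a disjoint union of copies of $\{|y(x)|<2\delta\}\subset M$, one
for each root. We regard $\psi_2$ as a function on this set.

Let $f_1,\dots,f_l$ generate the coordinate ring of the affine variety
$U^\circ$. For large $k$, the map
$h'=(\tau,\tau^kf_1,\dots,\tau^kf_l)$ is regular on $U$. It is an
immersion on $U^\circ$ and is proper on $\{|\tau|\geq\delta\}$.

The components of $h$ are regular on $U'^\circ=U^\circ\times_AA'$. So
they are polynomials in the $f_j$ whose coefficients are regular
functions on $A'^\circ$. Hence $|h|$ is bounded by a polynomial in
$|h'|$ on $\{|\tau|=\delta\}$. Since $|x||y|\geq\delta$ there, the same
is true of $\rho$ and $\psi_2$ by (i). Lemma 10, applied to
$(\tau,h',\psi_2)$, gives a continuous strictly psh exhaustion of $U$.
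A manifold with such an exhaustion is Stein [Nar].
\medskip

To identify the complex structure we use affine modifications [KZ].
Let $\{\tau=0\}$ be a smooth divisor in a smooth space $M$, and let $K$
be a smooth closed subspace of this divisor, with ideal
$I\subset\mathcal O_M$. We write $M[K]$ for the relative spectrum of
$\mathcal O_M[I/\tau]$. Where $I=(\tau,f)$, this is the hypersurface
$f=\tau\nu$ in $M\times\A^1$. The idea of moving one center to another
after adding variables appears in the work of Asanuma [As].
\medskip

{\bf Proposition 12}. {\em There is a tower $P\to W\to Y$ of affine
bundles, of ranks 2 and 3, such that $P$ is isomorphic over $A$ to an
affine bundle of rank 5 over $S$. All three bundles are trivial for
$\tau\neq0$.}
\medskip

{\em Proof}. (i): Put $\langle x,z\rangle=x_1z_2-x_2z_1$. Let $H$ be
the affine space of $2\times2$ matrices $w$ of trace 1, and denote the
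columns of $w$ by $w_1,w_2$. Consider the equations
$$\langle x,w_i\rangle=\tau^2\kappa_i\qquad(i=1,2)$$
in $w\in H$ and in two variables $\kappa_i$ of weight 1. They are
affine linear, and they are independent because $x\neq0$. So they
define an affine bundle of rank 3 over $Y'$. For $\tau\neq0$ this
bundle is $Y'^\circ\times H$. Gluing it to $S^\circ\times H$, we get
$W\to Y$.

Locally over $Y'$ we can write $w_i=\gamma_ix+\tau^2z_i$ with
$\gamma_i,z_i$ regular. On $\tau=0$ we have
$\gamma_1x_1+\gamma_2x_2=1$. There we also have
$y=\eta\langle\,\cdot\,,x\rangle$ for a unique $\eta$, of weight $-2$.

(ii): For $i=1,2$ and $\lambda\in\C$, let $\theta\in SL_2$ be the
transvection
$$z\mapsto z+\lambda\tau^{-1}\langle z,w_i\rangle w_i.$$
The formula $(v,t,w)\mapsto(\theta v\theta^{-1},t,w)$ defines an
action $\theta_i(\lambda)$ of $\G_a$ on $W^\circ$. Over $A'$ it reads
\begin{align*}
x&\mapsto x+\lambda\tau\kappa_iw_i,\\
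y&\mapsto y-\lambda\tau^{-1}y(w_i)\langle\,\cdot\,,w_i\rangle,\\
\kappa_j&\mapsto\kappa_j
+\lambda\kappa_i\tau^{-1}\langle w_i,w_j\rangle.
\end{align*}
Now $\tau^{-1}y(w_i)=\gamma_i+\tau y(z_i)$, and
$\langle w_i,w_j\rangle$ is divisible by $\tau^2$. So the action
extends to $W$. On $\tau=0$ it fixes $x,w,\kappa$ and sends $\eta$ to
$\eta-\lambda\gamma_i^2$.

(iii): In $W\times\A^2$, with coordinates $\lambda_1,\lambda_2$ on the
second factor, put
$$K_1=\{\tau=0,\ \eta=0\},\qquad
K_2=\{\tau=0,\ \eta=\lambda_1\gamma_1^2+\lambda_2\gamma_2^2\}.$$
The automorphism $(q,\lambda_1,\lambda_2)\mapsto
(\theta_1(\lambda_1)\theta_2(\lambda_2)q,\lambda_1,\lambda_2)$
preserves $t$ and maps $K_2$ onto $K_1$. Hence
$$P:=(W\times\A^2)[K_2]\cong(W\times\A^2)[K_1].$$
Locally over $W$, near $\tau=0$, the left hand side is given by
$\lambda_1\gamma_1^2+\lambda_2\gamma_2^2-\tau\nu=\eta$. As
$\gamma_1,\gamma_2$ have no common zero there, $P\to W$ is an affine
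bundle of rank 2.

The right hand side is $(W\times_YY[C])\times\A^2$, where $C=\{y=0\}$
is the union of the exceptional curves. The modification $Y[C]$
adjoins $y/\tau$, and so replaces $Y'$ by $S\times_AA'$. Therefore
$Y[C]=S$, which proves the proposition.
\medskip

In particular $U$, $Y$, $P$ and $S$ are homotopy equivalent. They are
contractible in Case I, and have the homotopy type of a 2-sphere in
Case II.
\medskip

{\bf Proposition 13}. {\em In Case I no affine open subspace of $U$
meets $Z_0$. In Case II no affine open subset of $U$ meets both $Z_0$
and $Z_1$.}
\medskip

{\em Proof}. Since $U$ is smooth and separated, the complement of a
non-empty affine open subspace is an effective Cartier divisor $D$.
Suppose that the open subspace meets $Z_{t_0}$. It cannot contain
$Z_{t_0}$, which is closed and not affine. So $D$ has positive degree
on $Z_{t_0}$ by Lemma 9 (1).

In Case I this is impossible, because $H^2(U,\mathbb Z)=0$.

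In Case II the fibers over $0$ and $1$ are principal prime divisors.
So $\mathrm{Pic}(U)=\mathrm{Pic}(U^\circ)=\mathrm{Pic}(Q)$, and this
group is generated by the eigenline bundle $\mathrm{Ker}(v-1)$. Near
$t=0$ the vector $x$ spans this bundle. Near $t=1$ it spans the dual
bundle $\mathrm{Ker}(v+1)$. Hence every line bundle on $U$ has
opposite degrees on $Z_0$ and $Z_1$, and they cannot both be positive.
\medskip

{\bf Theorem 14}. {\em Let $n\geq13$.}

(1) {\em There is a smooth separated algebraic space which is
biholomorphic to $\C^n$ and is not a scheme.}

(2) {\em There is a smooth algebraic variety which is biholomorphic to
the affine variety $Q\times\A^{n-2}$ and is not quasi-projective.}

{\em If we only ask that the spaces be Stein, such examples exist for
$n\geq8$.}
\medskip

{\em Proof}. Take $U\times\A^{n-8}$, in Case I for (1) and in Case II
for (2). It is Stein by Proposition 11 and contains $U$ as a closed
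subspace. By Proposition 13 it is not a scheme in Case I and not
quasi-projective in Case II. It remains to show that $U\times\C^5$ is
biholomorphic to $S\times\C^{10}$.

We use Danielewski's fiber product trick. By Proposition 12, the space
$U\times_YP$ is a tower of affine bundles of total rank 5 over $U$. It
is also a tower of affine bundles of total rank 10 over $S$.

Each underlying vector bundle is trivial for $\tau\neq0$, and the
components of $\tau=0$ in its base are principal divisors. So its
determinant is trivial. Its base has the homotopy type of a point or
a 2-sphere, so the bundle is topologically trivial.

Over a Stein manifold, an affine bundle has a holomorphic section by
Cartan's Theorem B. Moreover, a topologically trivial vector bundle
is holomorphically trivial by the Oka--Grauert principle. Since $U$
and $S$ are Stein, we can apply this to each tower one step at a time.
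We obtain biholomorphisms
$$U\times\C^5\cong U\times_YP\cong S\times\C^{10}.$$

{\bf Corollary 15}. {\em For $n\geq13$ there is a Moishezon manifold
$\bar X$ containing $\C^n$ as the complement of a normal crossing
divisor, such that no bimeromorphic map from $\bar X$ to a compact
K\"ahler manifold is an open embedding on $\C^n$.}
\medskip

{\em Proof}. Let $X$ be the space in Theorem 14 (1). Compactify it by
[CLO] and resolve the boundary to get $\bar X$. A compact K\"ahler
manifold bimeromorphic to $\bar X$ is projective [Mo], and the
bimeromorphic map is algebraic. If it were an open embedding on $X$,
then $X$ would be a scheme.
\medskip

{\bf Remark}. By Theorem 7, every K\"ahler metric on the spaces of
Theorem 14 gives infinite area to some algebraic curve. We do not
claim that the dimensions 8 and 13 are the least possible.

\end{document}
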